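\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=magenta,citecolor=blue]{hyperref}

\newtheorem{maintheorem}{Theorem}
\newtheorem{maincoro}[maintheorem]{Corollary}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\W}{\mathcal W}
\newcommand{\HH}{\mathcal H}
\newcommand{\RR}{\mathcal R}
\newcommand{\cN}{\mathcal N}
\newcommand{\UF}{\mathcal U\mathcal F}
\newcommand{\hcF}{\widehat{\mathcal F}}
\newcommand{\hM}{\widehat M}
\newcommand{\hU}{\widehat U}
\newcommand{\tL}{\widetilde L}
\newcommand{\hh}{\mathfrak h}
\newcommand{\eps}{\varepsilon}
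\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\Op}{\mathrm{Op}}
\newcommand{\Reg}{\mathrm{Reg}}
\newcommand{\Sing}{\mathrm{Sing}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\nv}{\nabla^{\mathrm v}}
\newcommand{\nh}{\nabla^{\mathrm h}}

\title{The foliated geodesic flow in nonpositive curvature\\ and transverse invariant measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the geodesic flow tangent to a foliation of a closed manifold by nonpositively curved leaves. We show that an invariant measure with absolutely continuous conditional measures on the unit tangent spheres always comes from a transverse invariant measure, and that these conditional measures are invariant by parallel transport. The dimension and the rank of the leaves are arbitrary.

When the leaves have rank one, we deduce that every Gibbs $su$-state is locally the product of the Liouville measure by a transverse invariant measure. Alvarez proved this in negative curvature. For a foliation with a single leaf we obtain the ergodicity of the Liouville measure on closed rank one manifolds of every dimension. Examples show that neither the curvature bound nor the rank hypothesis can be removed.
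\end{abstract}

\section{Introduction}

Throughout the paper $(M,\F)$ is a closed manifold with a smooth foliation of dimension $d\geq2$. Codimension zero is allowed. We fix a \emph{leafwise metric}: each leaf carries a $C^\infty$ Riemannian metric, which in foliated charts depends continuously on the plaque for the $C^\infty$ topology. The unit vectors tangent to $\F$ form a compact space $\hM$, with basepoint projection $pr:\hM\to M$. This space has a foliation $\hcF$ by the unit tangent bundles of the leaves, and a finer one $\UF$ by the spheres $T^1_x\F$. The geodesic flows of the leaves fit together into the \emph{foliated geodesic flow} $G_t$.

Integrating the volume of the plaques against a transverse holonomy invariant measure gives a measure on $M$. Doing the same with their Liouville measure gives a $G_t$-invariant measure on $\hM$. Both are called \emph{totally invariant}. We ask which regularity properties force a $G_t$-invariant measure to be of this form.

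\paragraph{Existence of invariant measures.}
Many foliations have no transverse invariant measure. The classical sufficient conditions, subexponential growth of a leaf \cite{Pl} and vanishing of the geometric entropy \cite{GLW}, require a low complexity. Alvarez found a condition of a different kind. If the leaves are negatively curved, then $G_t$ has stable and unstable foliations $\W^s$ and $\W^u$ (see also \cite{BGM}). A \emph{Gibbs $su$-state} is a $G_t$-invariant probability measure whose conditional measures on the plaques of both are equivalent to Lebesgue. The main result of \cite{Al} says that such a measure is totally invariant. This criterion is a key step in the work of Alvarez and Yang on physical measures \cite{AlY}.

The proof in \cite{Al} uses the uniform hyperbolicity of $G_t$ inside the leaves, which is lost when the curvature may vanish. Horospheres still define the foliations $\W^s$ and $\W^u$, so Gibbs $su$-states still make sense. Recall that a vector has \emph{rank one} if its geodesic carries no nonzero parallel normal Jacobi field, and that a leaf has rank one if it is tangent to at least one such vector. Negatively curved leaves have rank one.

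\begin{maintheorem}\label{thA}
Let $(M,\F)$ be a closed foliated manifold with a nonpositively curved leafwise metric, and let $\mu$ be a Gibbs $su$-state. Then the restriction of $\mu$ to the union of the leaves of rank one is zero or totally invariant. In particular, if all leaves have rank one, then $\mu$ is totally invariant and $\F$ has a transverse invariant measure.
\end{maintheorem}

\paragraph{Absolutely continuous invariant measures.}
Theorem \ref{thA} comes from a classification that involves neither the rank nor the horospheres. For a measure $\mu$ on $\hM$, let $(\mu_x)_{x\in M}$ be its conditional measures on the spheres $T^1_x\F$. We call this family \emph{parallel} if it can be chosen so that, in almost every leaf, the parallel transport along any path from $x$ to $y$ carries $\mu_x$ to $\mu_y$.

\begin{maintheorem}\label{thB}
Let $(M,\F)$ be a closed foliated manifold with a nonpositively curved leafwise metric. Let $\mu$ be a $G_t$-invariant probability measure whose conditional measures $\mu_x$ are absolutely continuous. Then
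\begin{enumerate}
\item $pr_\ast\mu$ is totally invariant, so $\F$ has a transverse invariant measure;
\item the family $(\mu_x)$ is parallel;
\item if $\mu$-almost every leaf has rank one, then $\mu$ is totally invariant.
\end{enumerate}
\end{maintheorem}

Conversely, absolutely continuous $\mu_x$ satisfying the first two items always define an invariant measure. The theorem applies to every invariant measure that is absolutely continuous with respect to the volume of $\hM$, and so extends \cite[Corollary B]{Al}. It also has the following consequence.

\begin{maincoro}\label{corC}
If the leaves are nonpositively curved and $\F$ has no transverse invariant measure, then the conditional measures $\mu_x$ of every $G_t$-invariant probability measure are almost all singular.
\end{maincoro}

For Gibbs $u$-states in negative curvature, this singularity underlies the extension \cite[Theorem E]{Al} of a theorem of Matsumoto \cite{Mat}.

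\paragraph{Ergodicity of the Liouville measure.}
Theorem \ref{thB} has content even when a transverse invariant measure is given.

\begin{maincoro}\label{corD}
Assume that all leaves are nonpositively curved and of rank one, and let $\mu$ be a totally invariant probability measure on $\hM$. Then every $G_t$-invariant Borel set is, modulo $\mu$, a union of leaves of $\hcF$, and $\mu$-almost every vector has rank one.

In particular, the geodesic flow of a closed connected smooth rank one manifold of nonpositive curvature is ergodic for the Liouville measure.
\end{maincoro}

The last assertion answers a classical question \cite{BK}. Ergodicity on the set of rank one vectors goes back to Pesin \cite{Pe}, Ballmann--Brin \cite{BB} and Burns \cite{Bu}. The difficulty is the measure of the complement. Recently Liu and Liu \cite{LL} gave criteria covering real-analytic metrics, and Lefeuvre \cite{Le} proved a partial Sobolev regularity for invariant $L^2$ functions on surfaces. F.~Rodriguez Hertz, J.~Rodriguez Hertz and Wu \cite{RRW} then settled the case of surfaces, with metrics of class $C^{3+\mathrm{Lip}}$. They also announced the result for closed rank one manifolds of every dimension. To our knowledge that proof has not appeared, and we do not rely on the announcement.

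\paragraph{Sharpness of the hypotheses.}
One may hope to drop the rank hypothesis from Theorem \ref{thA}, or the curvature hypothesis from Theorem \ref{thB}. Neither is possible.

\begin{maintheorem}\label{thE}
There are closed foliated manifolds without transverse invariant measure of each of the following types.
\begin{enumerate}
\item The leaves are nonpositively curved and $G_t$ has a Gibbs $su$-state.
\item For a prescribed $\eps>0$, the sectional curvatures of the leaves lie in $[-1,\eps]$, and $G_t$ preserves a probability measure that is equivalent to the volume of $\hM$ and has a real-analytic density.
\end{enumerate}
\end{maintheorem}

We do not know whether Theorem \ref{thB} holds for leaves without conjugate points.

\paragraph{Strategy.}
The square root of an invariant density is a vector $u$ in a Hilbert space of transverse half-densities, and $Xu=0$, where $X$ generates $G_t$. For smooth $u$, the energy method of Guillemin--Kazhdan and Pestov, in the form of \cite{GK,PSU}, would show that $u$ is parallel. We smooth $u$ and apply this method with an error term. We owe this plan to \cite{RRW}; the use of microlocal estimates for the problem began in \cite{Le}.

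In \cite{RRW} the error is controlled because the curvature vanishes on the support of the function under study. Here we use a virial inequality, in the spirit of the positive commutator method \cite{Mo}. It needs only the convexity of the norm of Jacobi fields. For this reason it applies to every invariant vector $u$, in every dimension, and does not require a transverse invariant measure.

\paragraph{Organization of the paper.}
Section \ref{s:transverse} introduces the Hilbert space and the operators acting on it. Section \ref{s:flow} collects what we need about nonpositive curvature. In Section \ref{s:parallel} we prove that invariant vectors are parallel, and in Section \ref{s:ac} we deduce Theorem \ref{thB} and its corollaries. Theorem \ref{thA} is proved in Section \ref{s:su} and Theorem \ref{thE} in Section \ref{s:examples}. The appendix contains a lemma on absolute continuity.

\section{Transverse measures and half-densities}\label{s:transverse}

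\subsection{Foliations and disintegration}

\paragraph{Transverse measures.}
Fix a finite good foliated atlas $U_i\simeq P_i\times T_i$ for $\F$, as in \cite[\S 2.1]{Al}. A plaque of $U_i$ meets at most one plaque of $U_j$, and this defines the holonomy maps $\tau_{ij}$. We put $\hU_i=pr^{-1}(U_i)$.

A family $\nu=(\nu_i)$ of finite measures on the $T_i$ is \emph{invariant} if the $\tau_{ij}$ preserve it, and \emph{quasi-invariant} if they preserve its null sets. In the latter case the saturation of a null set is null, because the $\tau_{ij}$ have countably many compositions. Every family is absolutely continuous with respect to a quasi-invariant one: add up its images under these compositions with summable weights. We write $\Leb\otimes\nu_i$ for the measure on $\hU_i$ obtained by integrating the Liouville measures of the plaques against $\nu_i$.

\paragraph{Negligible sets.}
Let $\G$ be a continuous foliation of $\hM$ with $C^1$ leaves. A Borel set is \emph{$\G$-negligible} if it meets every leaf in a set of zero volume. A finite measure is \emph{absolutely continuous along $\G$} if its conditional measures on the plaques are absolutely continuous. This holds exactly when it vanishes on all $\G$-negligible sets. The Lebesgue decomposition of the conditional measures writes every finite measure uniquely as the sum of such a measure and of one carried by a $\G$-negligible set.

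We will also use the following consequence of Fubini's theorem.
\begin{itemize}
\item[(F)] If every orbit of $G_t$ spends a null set of times in a Borel set $E$, then $E$ is null for every finite invariant measure.
\end{itemize}

\subsection{Transverse half-densities}

Let $\nu$ be quasi-invariant and put $\varrho_{ij}=d[(\tau_{ij}^{-1})_\ast\nu_j]/d\nu_i$. Let $\HH$ be the space of families $w=(w_i)$, with $w_i\in L^2(\hU_i,\Leb\otimes\nu_i)$, such that
\begin{equation}\label{e:glue}
w_i=\varrho_{ij}^{1/2}\,w_j\qquad\text{on }\hU_i\cap\hU_j.
\end{equation}
The measures $|w_i|^2\,\Leb\otimes\nu_i$ glue together into a measure on $\hM$, whose mass we call $\|w\|^2$. This makes $\HH$ a Hilbert space.

The factors $\varrho_{ij}$ are constant on plaques. Hence a differential operator along $\hcF$ acts on $\HH$, and its formal adjoint is the one computed in each leaf with the Liouville measure. Coefficients are always assumed smooth along the leaves, with transversally continuous derivatives. In particular $X$ is skew-symmetric. The same remarks apply to sections of vector bundles.

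\subsection{Leafwise pseudodifferential operators}\label{ss:pdo}

We use the longitudinal calculus introduced by Connes \cite{Co}, in its most elementary form. Cover $\hM$ by finitely many foliated charts for $\hcF$, each relatively compact in a larger chart contained in some $\hU_i$. Choose functions $\psi_a$ supported in these charts with $\sum\psi_a^2=1$. The Sobolev space $\HH^s$ has the norm given by
$$\|w\|_s^2=\sum_a\int\|\psi_aw(\cdot,t)\|^2_{H^s(\R^{2d-1})}\,d\nu(t).$$
The space $\HH^\infty=\bigcap_s\HH^s$ is dense in $\HH$.

Let $S^m$ be the space of Borel functions $p$ on the leafwise cotangent bundle $T^\ast\hcF$ which are smooth along the leaves and satisfy, in the charts,
$$|\partial_z^\alpha\partial_\zeta^\beta p|\leq C_{\alpha\beta}(1+|\zeta|)^{m-|\beta|}$$
uniformly in the transverse variable. Put $\Op(p)=\sum_a\psi_a\,p(z,D)\,\psi_a$, where $p(z,D)$ acts plaque by plaque. Note that $\Op(1)=1$. Let $\Psi^m$ consist of the finite sums of compactly supported operators of order $m$ of this kind in the charts, plus operators that are bounded from $\HH^{-s}$ to $\HH^s$ for all $s$. A family is \emph{bounded in $\Psi^m$} if it has such a representation with all symbol seminorms and all these operator norms bounded.

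The flow lifts to $T^\ast\hcF$ by $\zeta\mapsto (DG_{-t})^\ast\zeta$. We write $\dot p$ for the derivative of $p$ along this lift. The following properties hold, \emph{uniformly on bounded families}.
\begin{itemize}
\item[(P1)] $\Psi^m$ maps $\HH^s$ to $\HH^{s-m}$ and is stable under adjoints. Moreover $\Psi^m\Psi^{m'}\subset\Psi^{m+m'}$ and $[\Psi^m,\Psi^{m'}]\subset\Psi^{m+m'-1}$.
\item[(P2)] If $p\in S^m$ and $p'\in S^{m'}$, then $\Op(p)\Op(p')-\Op(pp')\in\Psi^{m+m'-1}$, while $\Op(p)^\ast-\Op(\bar p)$ and $[X,\Op(p)]-\Op(\dot p)$ belong to $\Psi^{m-1}$. A leafwise vector field $Z$ differs from $\Op(i\zeta(Z))$ by an element of $\Psi^0$.
\item[(P3)] (Sharp G\aa rding inequality.) If $p\in S^1$ and $p\geq0$, then $\mathrm{Re}\langle\Op(p)w,w\rangle\geq-C\|w\|^2$ for $w\in\HH^\infty$.
\end{itemize}
On a single plaque these are the standard results of \cite[\S 18.1]{Ho}, whose constants depend on finitely many seminorms. One then integrates over the transversal. The factors $\varrho_{ij}^{1/2}$ commute with every operator acting along plaques, and they compensate exactly the change of transverse measure from one chart to another.

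\paragraph{Mollifiers.}
Let $q\in S^2$ be a positive definite quadratic form on the fibers of $T^\ast\hcF$; we choose it in \S\ref{ss:convex}. Fix $\chi\in C_c^\infty((-1,1))$ with $0\leq\chi\leq1$ and $\chi=1$ near $0$. For $\lambda\geq1$ put
$$S_\lambda=\Op\big(\chi(q/\lambda^2)\big).$$
Then $S_\lambda\HH\subset\HH^\infty$, the family $S_\lambda$ is bounded in $\Psi^0$, and $\lambda(S_\lambda-1)$ is bounded in $\Psi^1$.

\begin{lemma}\label{l:friedrichs}
\begin{enumerate}
\item If $u\in\HH$ and $Xu=0$ in the weak sense, then $S_\lambda u\to u$ and $XS_\lambda u\to0$ in $\HH$ as $\lambda\to\infty$.
\item A symmetric operator $A\in\Psi^1$ is essentially self-adjoint on $\HH^\infty$, and for $w\in\HH^\infty$ the curve $s\mapsto e^{isA}w$ is smooth in $\HH^\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
The operators $S_\lambda-1$ and $[X,S_\lambda]$ are uniformly bounded on $\HH$ and tend to zero on $\HH^\infty$. So they tend to zero strongly, which gives the first item.

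The second one is the usual energy method. The smoothing symmetric operators $A_\lambda=S_\lambda^\ast AS_\lambda$ are bounded in $\Psi^1$. Their commutators with a differential operator of order $k$ are bounded in $\Psi^k$, so Gronwall's lemma gives $\|e^{isA_\lambda}w\|_k\leq C_ke^{C_k|s|}\|w\|_k$. Since $\lambda(A-A_\lambda)$ is bounded in $\Psi^2$, Duhamel's formula shows that $e^{isA_\lambda}w$ converges in $\HH$, hence by interpolation in every $\HH^k$. The limit is a unitary group which preserves $\HH^\infty$ and whose generator equals $iA$ there. A dense invariant subspace of the domain is a core.
\end{proof}

\section{The foliated geodesic flow of foliations with nonpositively curved leaves}\label{s:flow}

From now on, except in Section \ref{s:examples}, the leaves are nonpositively curved. By compactness their curvature tensor and its derivatives are bounded. We write $\gamma_v$ for the geodesic directed by $v$ and $\cN_v=v^\perp$. The operator $\RR(v)=-R(\cdot,v)v$ on $\cN_v$ is nonnegative, and the Jacobi equation reads $J''=\RR J$.

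\subsection{Convexity in the cotangent bundle}\label{ss:convex}

The tangent space to $\hcF$ at $v$ splits as $\R X\oplus\cN_v\oplus\cN_v$, the last two factors being horizontal and vertical. The map $DG_t$ sends $(Y(0),Y'(0))$ to $(Y(t),Y'(t))$ for every normal Jacobi field $Y$. To a covector $\zeta$ at $v$ we associate the normal Jacobi field $J$ along $\gamma_v$ determined by
\begin{equation}\label{e:covector}
\zeta(Y,Y')=\langle J(0),Y'\rangle-\langle J'(0),Y\rangle .
\end{equation}
Wronskians are constant, so the lifted flow preserves $\zeta(X)$ and replaces $J$ by $J(t+\cdot)$. Define
$$q=\zeta(X)^2+|J(0)|^2+|J(1)|^2,\qquad h=|J'(0)|^2+|J'(1)|^2 .$$
The form $q$ is positive definite because there are no conjugate points.

\begin{lemma}\label{l:convex}
We have $\dot q^2\leq4qh$. For $\lambda\geq1$, the function $\ell=(\lambda^2+q)^{1/2}$ satisfies $\ddot\ell\geq\lambda^2h/\ell^3$.
\end{lemma}

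\begin{proof}
The first inequality is Cauchy--Schwarz. Since $(|J|^2)''=2|J'|^2+2\langle\RR J,J\rangle$, we have $\ddot q\geq2h$. Therefore
$$\ddot\ell=\frac{\ddot q}{2\ell}-\frac{\dot q^2}{4\ell^3}\geq\frac h\ell-\frac{qh}{\ell^3}=\frac{\lambda^2h}{\ell^3}.\qedhere$$
\end{proof}

\subsection{The energy estimate}

Let $\nv$ and $\nh$ be the vertical and horizontal gradients, both with values in $\cN$. Together, $X$ and $\nh$ give all the derivatives along parallel transport. We use the following local identities \cite[\S 2]{PSU}:
\begin{equation}\label{e:comm}
[X,\nv]=-\nh,\qquad[X,\nh]=-\RR\nv,\qquad(\nv)^\ast\nh-(\nh)^\ast\nv=(d-1)X.
\end{equation}
The vertical Laplacian $\Delta=(\nv)^\ast\nv$ decomposes $\HH$ into spherical harmonics, $w=\sum_{k\geq0}w_k$, with eigenvalues $e_k=k(k+d-2)$. One has $X=X_++X_-$, where $X_\pm$ changes the degree $k$ by $\pm1$ \cite[\S 3]{PSU}. The next proposition repackages estimates from \cite{PSU}. We give the computation in order to check that it takes place in $\HH$.

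\begin{proposition}\label{p:energy}
There is $C=C(d)$ such that for all $w\in\HH^\infty$ and $k\geq0$
\begin{align}
\|\nh w_k\|^2+(2k+d-3)\|X_-w_k\|^2&\leq(2k+d-1)\|X_+w_k\|^2,\label{e:pestov}\\
\|X_+w_k\|^2&\leq C\,\|Xw\|\,\big(\|Xw\|+\|\nh w\|\big).\label{e:energy}
\end{align}
\end{proposition}

\begin{proof}
By \eqref{e:comm}, $[X,[X,\Delta]]=2(\nh)^\ast\nh+2(\nv)^\ast\RR\nv$. On the other hand
$$\tfrac12\langle[X,[X,\Delta]]w_k,w_k\rangle=(e_{k+1}-e_k)\|X_+w_k\|^2-(e_k-e_{k-1})\|X_-w_k\|^2 .$$
As $\RR\geq0$ and $e_{k+1}-e_k=2k+d-1$, this gives \eqref{e:pestov}.

Next, \eqref{e:comm} gives $2(\nv)^\ast\nh=[\Delta,X]+(d-1)X$. So for $j\geq1$ the component of degree $j$ of $(\nv)^\ast\nh w$ is
$$y_j=(j+d-2)X_+w_{j-1}-jX_-w_{j+1}.$$
The maps $e_j^{-1/2}\nv$ are isometric in degree $j$ and have mutually orthogonal ranges. Hence, by Bessel's inequality,
\begin{equation}\label{e:bessel}
\sum_{j\geq1}e_j^{-1}\|y_j\|^2\leq\|\nh w\|^2 .
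\end{equation}
Put $a_k=\|X_+w_k\|$ and $b_k=\|X_-w_k\|$. For $k\geq2$, \eqref{e:bessel} applied to $w_k$ gives
$$\|\nh w_k\|^2\geq\frac{k+d-1}{k+1}\,a_k^2+\frac{k-1}{k+d-3}\,b_k^2 .$$
Inserting this into \eqref{e:pestov}, we get $\big(2k+d-2-\frac{d-2}{k+d-3}\big)b_k^2\leq(2k+d-2)a_k^2$, and so
\begin{equation}\label{e:beurling}
b_k^2\leq(1+d/k^2)\,a_k^2\qquad(k\geq2).
\end{equation}

Let $r=Xw$, so that $r_j=X_+w_{j-1}+X_-w_{j+1}$. Then $|a_{j-1}-b_{j+1}|\leq\|r_j\|$ and
$$(2j+d-2)X_+w_{j-1}=jr_j+y_j .$$
With \eqref{e:bessel}, these two relations show that the sequences $(a_k)_{k\geq0}$ and $(b_k)_{k\geq2}$ have $\ell^2$ norms at most $2(\|r\|+\|\nh w\|)$. Finally, by \eqref{e:beurling},
$$a_k^2\leq\Big(1+\frac d{(k+2)^2}\Big)a_{k+2}^2+\|r_{k+1}\|\,(a_k+b_{k+2}).$$
We iterate this inequality. The product of the factors $1+d/k^2$ converges and $a_k\to0$, so Cauchy--Schwarz gives \eqref{e:energy}.
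\end{proof}

\subsection{Rank and horospheres}\label{ss:rank}

\paragraph{Rank one vectors.}
Let $\Reg\subset\hM$ be the invariant set of rank one vectors and let $\Sing$ be its complement. If $v\in\Reg$, there is $\tau>0$ such that no nonzero normal Jacobi field is parallel along $\gamma_v([-\tau,\tau])$. For such fields $|J|^2$ is convex and not affine on $[-\tau,\tau]$. By continuity there are $\theta<1$ and an open neighbourhood $O$ of $v$ in $\hM$ such that
\begin{equation}\label{e:contract}
|J(0)|\leq\theta\max\big(|J(-\tau)|,|J(\tau)|\big)
\end{equation}
for every normal Jacobi field along $\gamma_w$ with $w\in O$. In particular $\Reg$ is open.

\paragraph{Riemannian holonomy.}
We use the theorems of de Rham and Berger--Simons \cite{Si} in the following form. If the holonomy group of a complete simply connected Riemannian manifold is not transitive on unit tangent spheres, then the manifold is a nontrivial product or a symmetric space of rank at least two. In both cases it has no vector of rank one. Hence:
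\begin{itemize}
\item[(H)] If a leaf has rank one, the holonomy group of its universal cover is transitive on unit tangent spheres.
\end{itemize}

\paragraph{Invariant foliations.}
Let $\tL$ be the universal cover of a leaf and let $v\in T^1\tL$. The Busemann function $\beta_v(x)=\lim_{t\to\infty}(\dist(x,\gamma_v(t))-t)$ is convex and of class $C^2$, and its Hessian is uniformly bounded \cite{HI,Ba}. Put
$$W^{cs}(v)=\{-\nabla\beta_v(x):x\in\tL\},\qquad W^s(v)=\{-\nabla\beta_v(x):\beta_v(x)=0\},$$
and $W^{cu}(v)=-W^{cs}(-v)$, $W^u(v)=-W^s(-v)$. On bounded sets, the limits defining $\beta_v$ and $\nabla\beta_v$ are uniform over all leaves, by comparison with Euclidean triangles. These manifolds therefore project to continuous foliations $\W^{cs},\W^s,\W^{cu},\W^u$ of $\hM$ with $C^1$ leaves. In negative curvature they are the foliations of \cite{Al}.

\section{Invariant half-densities are parallel}\label{s:parallel}

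\begin{theorem}\label{t:parallel}
Let $\nu$ be any quasi-invariant transverse measure, and let $u\in\HH$ satisfy $Xu=0$ in the weak sense. Then $Xu_k=0$ and $\nh u_k=0$ for every $k\geq0$.
\end{theorem}

\paragraph{Strategy of the proof.}
By \eqref{e:energy}, it suffices to show that $\|XS_\lambda u\|\,\|\nh S_\lambda u\|\to0$. The trivial bounds for the two factors are $o(1)$ and $o(\lambda)$, and we will gain $\lambda^{1/2}$ on each.

Formally $\langle[X,A]u,u\rangle=0$ for every operator $A$, and for $A=\Op(\dot\ell)$ the commutator has the nonnegative symbol $\ddot\ell$. Since $u$ is only square integrable, this identity is available only for bounded operators. So we use a bounded increasing function of $A$. The price is a double commutator, and it stays bounded if we first lower the order of $A$ to $1/2$ at very high frequencies.

\subsection{A virial inequality}

\begin{lemma}\label{l:virial}
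Let $A\in\Psi^1$ be symmetric. Put $B=[X,A]$ and $\Gamma=\frac12\int_{-1}^1e^{isA}\,ds$. Then for $w\in\HH^\infty$
$$|\langle B\Gamma w,\Gamma w\rangle|\leq\pi\|w\|\,\|Xw\|+\|w\|\sup_{|s|\leq2}\big\|[A,[A,B]]e^{isA}w\big\| .$$
\end{lemma}

\begin{proof}
Let $s,t,t'$ be independent random variables, uniform in $[-1,1]$, and let $\sigma=s+t$. The function
$$F(x)=\int_0^x\Big(\frac{\sin y}y\Big)^2dy=\E\,\frac{e^{i\sigma x}-1}{i\sigma}$$
satisfies $|F|\leq\pi/2$. By Lemma \ref{l:friedrichs}, $F(A)w$ and $\Gamma w$ belong to $\HH^\infty$. Since $X$ is skew-symmetric,
\begin{equation}\label{e:bounded}
|\langle[X,F(A)]w,w\rangle|\leq\pi\|w\|\,\|Xw\| .
\end{equation}
Put $g_\sigma(r)=\langle e^{i(\sigma/2+r)A}Be^{i(\sigma/2-r)A}w,w\rangle$. Duhamel's formula
$$[X,e^{i\sigma A}]=i\int_0^\sigma e^{iyA}Be^{i(\sigma-y)A}\,dy$$
and the definition of $\Gamma$ give
$$\langle[X,F(A)]w,w\rangle=\E\,g_\sigma\Big(\frac{t'\sigma}2\Big),\qquad\langle B\Gamma w,\Gamma w\rangle=\E\,g_\sigma\Big(\frac{s-t}2\Big).$$
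In both expressions the argument of $g_\sigma$ lies in $[-1,1]$, and its conditional law given $\sigma$ is symmetric. By Taylor's formula, each of them differs from $\E\,g_\sigma(0)$ by at most $\frac12\sup|g_\sigma''(r)|$, the supremum being over $|\sigma|\leq2$ and $|r|\leq1$. Finally
$$g_\sigma''(r)=-\langle e^{i(\sigma/2+r)A}[A,[A,B]]e^{i(\sigma/2-r)A}w,w\rangle ,$$
and we conclude with \eqref{e:bounded}.
\end{proof}

\subsection{A gain of half a derivative}

\begin{proposition}\label{p:gain}
Let $u\in\HH$ satisfy $Xu=0$. Let $(c_\lambda)_{\lambda\geq1}$ be a bounded family in $S^1$ such that $|c_\lambda|^2\leq h$, and $c_\lambda=0$ wherever $q\geq\lambda^2$. Then $\|\Op(c_\lambda)u\|=o(\lambda^{1/2})$ as $\lambda\to\infty$.
\end{proposition}

\begin{proof}
\emph{Step 1. The operators.} For $N\geq\lambda\geq1$ put
$$\ell=(\lambda^2+q)^{1/2},\qquad\alpha=\frac{\dot\ell}{(N+\ell)^{1/2}},\qquad\omega=\Big(\frac N{N+\ell}\Big)^{1/2}.$$
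All bounds in this step are uniform in $\lambda$ and $N$. Every real power $f$ of $\ell$ or of $N+\ell$ satisfies $|\partial_z^\gamma\partial_\zeta^\beta f|\leq Cf\,(1+|\zeta|)^{-|\beta|}$. Hence $\ell^{-1}$ is bounded in $S^{-1}$, $(N+\ell)^{-1/2}$ is bounded in $S^{-1/2}$, and $\lambda/\ell$ and $\omega$ are bounded in $S^0$. Since $\dot\ell=\dot q/(2\ell)$ and $\sqrt N\alpha=\omega\dot\ell$, the families
$$\alpha,\qquad\sqrt N\alpha,\qquad\lambda\sqrt N\alpha$$
are bounded in $S^{1/2}$, $S^1$ and $S^2$ respectively. Define
\begin{gather*}
A=\tfrac12\big(\Op(\alpha)+\Op(\alpha)^\ast\big),\qquad B=\sqrt N\,[X,A],\\
D=[A,[A,B]],\qquad Q=\lambda^{-1/2}\Op(c_\lambda).
\end{gather*}
Then $A$ is bounded in $\Psi^{1/2}$ and $B$ is bounded in $\Psi^1$. A commutator with $A$ lowers the order by $1/2$, so \emph{$D$ is bounded in $\Psi^0$}. By the support condition on $c_\lambda$, the operator $Q$ is bounded in $\Psi^{1/2}$ and has norm $O(\lambda^{1/2})$ on $\HH$. Moreover, for each fixed $z\in\HH^\infty$,
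\begin{equation}\label{e:small}
\sqrt N\|Az\|+\|A^2z\|+\|Bz\|+\|Dz\|+\|Q^\ast Qz\|=O(1/\lambda).
\end{equation}
In particular $Du\to0$ as $\lambda\to\infty$.

\emph{Step 2. Positivity.} Consider the symmetric operator
$$P=B+\tfrac12A^2-\tfrac18Q^\ast Q .$$
Differentiating $\alpha$ gives $\sqrt N\dot\alpha=\omega(\ddot\ell-\alpha^2/2)$. So by (P2), $P$ differs by a bounded family in $\Psi^0$ from $\Op(p)$, where
$$p=\omega\ddot\ell+\frac{1-\omega}2\,\alpha^2-\frac{|c_\lambda|^2}{8\lambda}$$
is bounded in $S^1$. We have $\omega\leq1$. On the support of $c_\lambda$ we have $\ell\leq\sqrt2\lambda$ and $\omega\geq1/2$. Lemma \ref{l:convex} thus shows that $p\geq0$ everywhere. By (P3) there is $C_0$, independent of $\lambda$ and $N$, such that
\begin{equation}\label{e:garding}
\langle Pw,w\rangle\geq-C_0\|w\|^2\qquad(w\in\HH^\infty).
\end{equation}

\emph{Step 3. The test vectors.} For $z\in\HH^\infty$ and $|s|\leq2$ we have $\|e^{isA}u-u\|\leq2\|u-z\|+2\|Az\|$. By \eqref{e:small}, for each $\lambda$ we can therefore choose $N=N(\lambda)\geq\lambda$ so large that
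$$\sup_{|s|\leq2}\|e^{isA}u-u\|\leq1/\lambda .$$
Then, by Lemma \ref{l:friedrichs}, we choose $u'_\lambda\in\HH^\infty$ with $\|u'_\lambda-u\|\leq1/\lambda$ and $\sqrt N\|Xu'_\lambda\|\leq1/\lambda$. Let $w_\lambda=\Gamma u'_\lambda$, with $\Gamma$ as in Lemma \ref{l:virial}. Since $A\Gamma=\sin A$,
$$\|w_\lambda-u\|\leq2/\lambda,\qquad\|Aw_\lambda\|\leq2/\lambda .$$
For $|s|\leq2$ we have $\|De^{isA}u'_\lambda\|\leq\|Du\|+O(1/\lambda)$. Hence Lemma \ref{l:virial}, multiplied by $\sqrt N$, gives $\langle Bw_\lambda,w_\lambda\rangle\to0$. It follows that
\begin{equation}\label{e:upper}
\langle Pw_\lambda,w_\lambda\rangle=-\tfrac18\|Qw_\lambda\|^2+o(1).
\end{equation}

\emph{Step 4. Conclusion.} Fix $z\in\HH^\infty$. By \eqref{e:small}, $Pz\to0$. So \eqref{e:garding} gives
$$\langle Pw_\lambda,w_\lambda\rangle=\langle P(w_\lambda-z),w_\lambda-z\rangle+o(1)\geq-C_0\|u-z\|^2+o(1).$$
Since $z$ can be taken arbitrarily close to $u$, we get $\liminf\langle Pw_\lambda,w_\lambda\rangle\geq0$. By \eqref{e:upper}, $Qw_\lambda\to0$. As $\|Q(w_\lambda-u)\|=O(\lambda^{-1/2})$, we conclude that $Qu\to0$.
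\end{proof}

\subsection{Proof of Theorem \ref{t:parallel}}

Put $u^\lambda=S_\lambda u$. Using local frames and a partition of unity, write $\|\nh w\|^2=\sum_a\|Z_aw\|^2$, where the $Z_a$ are finitely many horizontal vector fields orthogonal to $X$, of length at most $1$. By \eqref{e:covector}, $\zeta(Z_a)^2\leq h$. By (P2),
$$Z_au^\lambda=i\,\Op\big(\zeta(Z_a)\,\chi(q/\lambda^2)\big)u+O(1).$$
Proposition \ref{p:gain} thus gives $\|\nh u^\lambda\|=o(\lambda^{1/2})$.

Since $Xu=0$ and $\lambda(S_\lambda-1)$ is bounded in $\Psi^1$, we also have
$$\lambda Xu^\lambda=[X,\lambda(S_\lambda-1)]u=\Op\big(\lambda^{-1}\dot q\,\chi'(q/\lambda^2)\big)u+O(1).$$
The symbol on the right is bounded in $S^1$ and vanishes where $q\geq\lambda^2$. By Lemma \ref{l:convex}, its square is at most a constant times $h$. Proposition \ref{p:gain} gives $\|Xu^\lambda\|=o(\lambda^{-1/2})$.

Now \eqref{e:energy} shows that $X_+u^\lambda_k\to0$ for every $k$. By \eqref{e:pestov}, $\nh u^\lambda_k\to0$ and $X_-u^\lambda_k\to0$; for $k=0$, recall that $X_-u_0^\lambda=0$. Since $u^\lambda_k\to u_k$, the theorem follows.\hfill$\square$

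\section{Absolutely continuous measures and transverse invariant measures}\label{s:ac}

\paragraph{From the spheres to the leaves.}
For invariant measures, regularity along the spheres propagates to the whole leaves.

\begin{lemma}\label{l:spheres}
Let $\mu$ be a finite $G_t$-invariant measure. Its absolutely continuous parts along $\UF$ and along $\hcF$ coincide, and they are $G_t$-invariant.
\end{lemma}

\begin{proof}
By Fubini's theorem, a $\UF$-negligible set is $\hcF$-negligible. Conversely, let $E$ be $\hcF$-negligible. The set $K$ of points $x$ such that $E\cap T^1_x\F$ has positive measure meets every leaf of $\F$ in a null set. Let $E'$ be the set of vectors whose geodesic spends a positive measure of times in $K$. Integrating in polar coordinates at each point shows that $E'$ is $\UF$-negligible. So is $E\setminus pr^{-1}(K)$, and $\mu(pr^{-1}(K)\setminus E')=0$ by (F).

Thus $E$ is contained in the union of a $\UF$-negligible set and a $\mu$-null set, and the two decompositions coincide. They are invariant because $G_t$ preserves the class of $\hcF$-negligible sets.
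\end{proof}

\begin{proof}[Proof of Theorem \ref{thB}]
By Lemma \ref{l:spheres}, $\mu$ is absolutely continuous along $\hcF$. Choose a quasi-invariant $\nu$ with respect to which the projections of $\mu$ to the $T_i$ are absolutely continuous. On $\hU_i$ the measure $\mu$ has a density with respect to $\Leb\otimes\nu_i$. The square roots of these densities satisfy \eqref{e:glue}, so they define a unit vector $u\in\HH$. The flow preserves both $\mu$ and the Liouville measure of the leaves. Hence the densities are locally invariant under the flow, and $Xu=0$.

Apply Theorem \ref{t:parallel}. On $\nu$-almost every plaque, $u_k$ is a section of the bundle of spherical harmonics of degree $k$ whose weak covariant derivative vanishes. It therefore agrees almost everywhere with a smooth parallel section. After discarding a saturated null set, we may assume that this holds for all $k$ on all plaques, and that \eqref{e:glue} holds on all overlaps. Then, in each chart, the functions $u(x,\cdot)=\sum_ku_k(x,\cdot)\in L^2(T^1_x\F)$ are carried to one another by parallel transport inside the plaque.

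In particular, the integral of $u^2$ over $T^1_x\F$, computed in $\hU_i$, depends only on the plaque of $x$. It defines a function $g_i$ on $T_i$. By \eqref{e:glue}, $g_i=\varrho_{ij}\cdot g_j\circ\tau_{ij}$, which means that the family $(g_i\nu_i)$ is holonomy invariant. It is finite because the volumes of the plaques are bounded below. The measure $pr_\ast\mu$ is the associated totally invariant measure. The conditional measure $\mu_x$ has density $u(x,\cdot)^2/g_i$, so the family $(\mu_x)$ is parallel. This proves the first two items.

On a leaf of rank one, (H) shows that a parallel spherical harmonic is constant on each sphere. So $u_k=0$ for $k\geq1$, and $u$ is constant on plaques. This proves the third item.
\end{proof}

For the converse mentioned in the introduction, observe that the spherical harmonic components of a parallel density are constant along the orbits of $G_t$.

\begin{proof}[Proof of Corollary \ref{corC}]
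By Lemma \ref{l:spheres}, the absolutely continuous part along $\UF$ of an invariant measure is invariant. If it were nonzero, Theorem \ref{thB} would give a transverse invariant measure.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corD}]
Let $E$ be an invariant Borel set with $\mu(E)>0$. By Theorem \ref{thB}, $\mu_{|E}$ is totally invariant. Its density with respect to $\mu$ is the indicator function of $E$, which is therefore essentially constant on almost every plaque, hence on almost every leaf. Apply this to $E=\Reg$. This set is open and meets every leaf, so it has full measure.
\end{proof}

\section{Gibbs $su$-states}\label{s:su}

Let $\mu$ be a Gibbs $su$-state. We study separately its restrictions to $\Reg$ and to $\Sing$.

\subsection{The regular part}

Cover $\Reg$ by countably many open sets $O'_n$, each relatively compact in an open set $O_n$ on which \eqref{e:contract} holds. Say that $w$ has \emph{type $n$} if the set of times $s\geq0$ with $G_s(w)\in O'_n$ has positive lower density. By Birkhoff's theorem, $\mu$-almost every vector of $\Reg$ has some type.

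For $w\in T^1\tL$ and $x\in\tL$, let $\hh_x(w)=-\nabla\beta_w(x)$ be the vector at $x$ asymptotic to $w$. The next lemma is a form of Pesin's absolute continuity. Since our leaves are not compact, we prove it in the appendix.

\begin{lemma}\label{l:ac}
For each $n$ there is $\eps_n>0$ with the following property. Let $\Sigma\subset T^1\tL$ be an unstable manifold, let $x\in\tL$, and let $\Sigma_x$ be the set of $w\in\Sigma$ of type $n$ such that $\dist(pr(w),x)<\eps_n$. If $E\subset T^1_x\tL$ has zero measure, then so does $\Sigma_x\cap\hh_x^{-1}(E)$ in $\Sigma$.
\end{lemma}

\begin{proposition}\label{p:reg}
The measure $\mu_{|\Reg}$ is absolutely continuous along $\UF$.
\end{proposition}

\begin{proof}
First, $\mu$ is absolutely continuous along $\W^{cs}$. Indeed, the vectors whose orbit spends a positive measure of times in a given $\W^{cs}$-negligible set form a $\W^s$-negligible set, and (F) takes care of the other ones.

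Let $E$ be $\UF$-negligible. Let $E^\sharp$ be the set of $v$ such that $E$ has positive volume in every neighbourhood of $v$ in $W^{cs}(v)$. The set $E\setminus E^\sharp$ is $\W^{cs}$-negligible, hence $\mu$-null.

Fix $n$ and an unstable manifold $\Sigma\subset T^1\tL$, and lift $E$ to $T^1\tL$. By Lemma \ref{l:ac} and Fubini's theorem, for almost every $w\in\Sigma$ of type $n$, the set of $x$ within distance $\eps_n$ of $pr(w)$ such that $\hh_x(w)\in E$ is null. Since $x\mapsto\hh_x(w)$ is a $C^1$ parametrization of $W^{cs}(w)$, such a $w$ is not in $E^\sharp$. Thus the vectors of type $n$ in $E^\sharp$ form a $\W^u$-negligible set, which is $\mu$-null. It follows that $\mu(E\cap\Reg)=0$.
\end{proof}

\subsection{The singular part}

\begin{lemma}\label{l:saturated}
The support $\Lambda$ of $\mu_{|\Sing}$ is saturated by $\W^{cs}$ and by $\W^{cu}$.
\end{lemma}

\begin{proof}
Let $\mathcal Y$ be the set of vectors whose forward orbit accumulates on a point of $\Reg$. It is contained in $\Reg$, and equal to it modulo $\mu$ by Poincar\'e recurrence. We claim that $\mathcal Y$ is saturated by $\W^s$.

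Suppose that $G_{t_k}(v)\to v_\infty\in\Reg$, and let $w\in W^s(v)$. In the universal cover, $\dist(\gamma_v(t),\gamma_w(t))$ decreases to some $\delta\geq0$. Read in exponential coordinates at $\gamma_v(t_k)$, the metrics converge smoothly to that of the universal cover of the leaf of $v_\infty$. Along a subsequence, $\gamma_w(t_k+\cdot)$ converges to a geodesic at constant distance $\delta$ from $\gamma_{v_\infty}$, which starts on the stable horosphere of $v_\infty$. If $\delta>0$, these two geodesics bound a flat strip \cite{Ba}, which is impossible since $v_\infty$ has rank one. So $\delta=0$ and $G_{t_k}(w)\to v_\infty$ along the subsequence. This proves the claim.

Hence $\mu_{|\Sing}$ is the restriction of $\mu$ to a $\W^s$-saturated set, and its conditional measures on stable plaques are equivalent to Lebesgue. Its support is therefore saturated by $\W^s$. Reversing time, it is saturated by $\W^u$, and it is invariant under the flow.
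\end{proof}

The next argument is adapted from the approach of Eberlein and Heber to rank rigidity \cite{EH}.

\begin{proposition}\label{p:sing}
The set $\Lambda$ contains no vector tangent to a leaf of rank one.
\end{proposition}

\begin{proof}
Suppose that $\Lambda$ meets $T^1L$, and let $\widetilde\Lambda\subset T^1\tL$ be the lift of $\Lambda\cap T^1L$. By Lemma \ref{l:saturated}, it meets every fiber in a nonempty compact set. For $v\in T^1_x\tL$, let $f(v)$ be the maximum of $\langle v,w\rangle$ over $w\in\widetilde\Lambda\cap T^1_x\tL$. The two saturation properties give
$$f(v)=\sup_{w\in\widetilde\Lambda}\big(-d\beta_w(v)\big)=\sup_{w\in\widetilde\Lambda}d\beta_{-w}(v).$$
Busemann functions are convex, so the first supremum is nonincreasing along the flow and the second one is nondecreasing. Thus $f$ is invariant. It is also globally Lipschitz, since the Hessians of Busemann functions are uniformly bounded.

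Let $v$ be a point where $f$ is differentiable, and let $\zeta=d_vf$. Then $\zeta(X)=0$, and the orbit of $\zeta$ under the lifted flow is bounded. The Jacobi field $J$ of \eqref{e:covector} is therefore bounded on $\R$, and so it is parallel by convexity. This means that $\zeta$ vanishes on all horizontal vectors. The horizontal derivatives of the Lipschitz function $f$ thus vanish almost everywhere, and $f$ is invariant by parallel transport.

So is $\widetilde\Lambda=\{f=1\}$. If $L$ had rank one, (H) would give $T^1L\subset\Lambda$. This is absurd, since $\Lambda$ is contained in the closed set $\Sing$.
\end{proof}

\paragraph{End of the proof of Theorem \ref{thA}.}
By Proposition \ref{p:sing}, the restriction of $\mu$ to the union of the leaves of rank one is $\mu_{|\Reg}$. This measure is invariant, and it is absolutely continuous along $\UF$ by Proposition \ref{p:reg}. If it is nonzero, the third item of Theorem \ref{thB} shows that it is totally invariant.\hfill$\square$

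\section{Two examples}\label{s:examples}

We now prove Theorem \ref{thE}. Let $M_0$ be the quotient of $PSL_2(\R)$ by a torsion-free cocompact lattice acting on the left. It carries the left invariant vector fields $H,E_+,E_-$, with $[H,E_\pm]=\pm E_\pm$. They all preserve the Haar measure $m_0$.

A leafwise divergence has zero integral against a totally invariant measure, as one sees with a partition of unity. So a foliation that carries a tangent vector field with constant nonzero leafwise divergence has no transverse invariant measure.

\paragraph{Leaves of higher rank.}
Let $\F_0$ be the foliation of $M_0$ spanned by $H$ and $E_+$, declared orthonormal. Its leaves are hyperbolic surfaces, and $H$ has leafwise divergence $-1$. Foliate $M=M_0\times S^1$ by the products $L\times S^1$, with the product metric. These leaves are nonpositively curved, and there is no transverse invariant measure.

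Let $V$ be the unit vector field tangent to $S^1$, and let $\mu$ be the image under $V:M\to\hM$ of the normalized measure $m_0\times\Leb$. It is invariant under $G_t$. The stable and unstable manifolds of a vector of $V(M)$ coincide, and they have the form $V(L\times\{s\})$. Hence $\mu$ is a Gibbs $su$-state.

\paragraph{Leaves with a little positive curvature.}
Let $b=1/(2n+1)$, with $n\geq1$ so large that $b\leq\eps$. On $M=M_0\times M_0$ consider the fields
$$Y_1=(E_+,0),\qquad Y_2=(0,E_-),\qquad Y_3=(H,bH).$$
They satisfy $[Y_3,Y_1]=Y_1$, $[Y_3,Y_2]=-bY_2$ and $[Y_1,Y_2]=0$, so they span a foliation. Declare them orthonormal. The leaves are locally isometric to
$$e^{-2z}dx^2+e^{2bz}dy^2+dz^2,\qquad\text{with }Y_1=e^z\partial_x,\quad Y_2=e^{-bz}\partial_y,\quad Y_3=\partial_z .$$
The curvature operator is diagonal in this frame, with sectional curvatures $-1$, $-b^2$ and $b$. So all sectional curvatures lie in $[-1,\eps]$. The leafwise divergence of $Y_3$ is $b-1\neq0$, so there is no transverse invariant measure.

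Identify $\hM$ with $M\times S^2$ by writing $v=\sum p_iY_i$. The momenta $e^{-z}p_1$ and $e^{bz}p_2$ are conserved along geodesics, and one finds $X=\sum p_iY_i+\Xi$, where
$$\Xi=p_1p_3\,\partial_{p_1}-bp_2p_3\,\partial_{p_2}+(bp_2^2-p_1^2)\,\partial_{p_3}.$$
On $\R^3$ the field $\Xi$ preserves $|p|^2$ and has divergence $(1-b)p_3$. Moreover
$$\Xi(p_2^{2n})=-2nb\,p_3\,p_2^{2n}=-(1-b)\,p_3\,p_2^{2n}.$$
Hence $\Xi$ preserves the measure $p_2^{2n}\,\Leb_{S^2}$. For each fixed $p$, the field $\sum p_iY_i$ preserves $m_0\times m_0$. Therefore $G_t$ preserves $m_0\times m_0\times p_2^{2n}\,\Leb_{S^2}$, which is finite and equivalent to the volume of $\hM$.\hfill$\square$

\section{Appendix: absolute continuity}

We prove Lemma \ref{l:ac}. We take $\eps_n\leq1$ and will decrease it once in Step 3. The letter $C$ denotes constants that depend only on the leafwise metric. The letter $K$ denotes constants that may also depend on the vector $w$, but not on the time $t$.

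\paragraph{Step 1. Approximating the holonomy.}
The manifold $\Sigma$ consists of the gradients of a Busemann function $\beta$ along the horosphere $\{\beta=0\}$. We give $\Sigma$ the volume of this horosphere. For $t\geq2$, let $\hh_{x,t}(w)$ be the unit vector at $x$ pointing to $y=\gamma_w(t)$. These maps are $C^1$ and converge pointwise to $\hh_x$. If $\Sigma_x$ is nonempty, then $\beta(x)<t$. By convexity, a ray from $x$ then meets $\{\beta=t\}$ at most once, so $\hh_{x,t}$ is injective.

It suffices to prove that for every $w\in\Sigma_x$
\begin{equation}\label{e:jac}
\inf_{t\geq2}\,\mathrm{Jac}\,\hh_{x,t}(w)>0 .
\end{equation}
Indeed, consider the subset of $\Sigma_x$ where the infimum is at least $1/k$. The image of its volume under $\hh_{x,t}$ is at most $k$ times the Lebesgue measure of $T^1_x\tL$. This inequality passes to the weak limit, and $k$ is arbitrary.

Let $\Theta(x,y)=\Theta(y,x)$ be the volume density at $y$ in polar coordinates centered at $x$. Let $x_0=pr(w)$, and let $Y^u$ be the unstable Jacobi tensor along $\gamma_w$ with $Y^u(0)=\mathrm{Id}$. Then
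$$\mathrm{Jac}\,\hh_{x,t}(w)=\frac{\det Y^u(t)\,\cos\vartheta}{\Theta(x,y)},$$
where $\vartheta$ is the angle at $y$ between $x$ and $x_0$. Comparison with Euclidean triangles gives $\cos\vartheta\geq1/2$. So \eqref{e:jac} follows from the two estimates
$$\Theta(x_0,y)\leq K\det Y^u(t),\qquad\Theta(y,x)\leq K\,\Theta(y,x_0).$$

\paragraph{Step 2. The first estimate.}
The Jacobi tensor that vanishes at $0$ with derivative $\mathrm{Id}$ is
$$Y^u(t)\int_0^t\big(Y^u(s)^\ast Y^u(s)\big)^{-1}ds,$$
and its determinant is $\Theta(x_0,y)$. The norm of an unstable Jacobi field $J$ is nondecreasing. So \eqref{e:contract} gives $|J(s+\tau)|\geq\theta^{-1}|J(s)|$ whenever $G_s(w)\in O_n$. Since $w$ has type $n$, the norm $\|Y^u(s)^{-1}\|$ decays exponentially. The integral is thus bounded in $t$, which proves the first estimate.

\paragraph{Step 3. Exponential convergence of geodesics.}
Let $x_1$ be the point at distance $t$ from $y$ on the ray from $y$ through $x$. Spheres of radius at least $1$ have uniformly bounded second fundamental forms. Hence $\Theta(y,x)\leq C\,\Theta(y,x_1)$, and the radial projection of the segment $[x_0,x]$ to the sphere of center $y$ and radius $t$ is a path $(x_\sigma)_{\sigma\in[0,1]}$ of speed at most $C\eps_n$.

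Let $c_\sigma:[0,t]\to\tL$ be the unit speed geodesic from $x_\sigma$ to $y$, and let $J_\sigma=\partial_\sigma c_\sigma$. This Jacobi field is normal and vanishes at $t$, so its norm is nonincreasing. Since the curvature is bounded, $|J'_\sigma(s)|$ is at most $C$ times the maximum of $|J_\sigma|$ on $[s-1,s+1]\cap[0,t]$. Thus $\dot c_\sigma(s)$ stays within distance $C\eps_n$ of $G_s(w)$.

We choose $\eps_n$ so small that $\dot c_\sigma(s)\in O_n$ whenever $G_s(w)\in O'_n$. For such $s\in[\tau,t-\tau]$, inequality \eqref{e:contract} gives $|J_\sigma(s)|\leq\theta|J_\sigma(s-\tau)|$. Since $w$ has type $n$, it follows that
\begin{equation}\label{e:expo}
|J_\sigma(s)|+|J'_\sigma(s)|\leq Ke^{-s/K}\qquad(0\leq s\leq t,\ 0\leq\sigma\leq1).
\end{equation}

\paragraph{Step 4. Distortion control.}
Choose orthonormal frames at $y$ with first vector $\dot c_\sigma(t)$, turning with $\sigma$ at speed at most $|J'_\sigma(t)|$. Extend them by parallel transport along $c_\sigma$. At time $s$, their covariant derivative in $\sigma$ is bounded by $|J'_\sigma(t)|+C\int_s^t|J_\sigma|$. Let $\RR_\sigma(s)$ be the matrix of $\RR(\dot c_\sigma(s))$ in these frames. Since $R$ and $\nabla R$ are bounded, \eqref{e:expo} gives, after increasing $K$,
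$$\|\RR_1(s)-\RR_0(s)\|\leq Ke^{-s/K}.$$

Let $U_\sigma(s)\geq0$ be the second fundamental form at $c_\sigma(s)$ of the sphere centered at $y$. In terms of the radius $r=t-s$, it satisfies $\partial_rU_\sigma+U_\sigma^2=\RR_\sigma$ and $U_\sigma=r^{-1}\mathrm{Id}+O(r)$. The difference $\delta U=U_1-U_0$ therefore vanishes at $r=0$ and solves
$$\partial_r\delta U=-U_1\,\delta U-\delta U\,U_0+\RR_1-\RR_0 .$$
Since $U_0$ and $U_1$ are nonnegative, $\|\delta U(s)\|\leq\int_s^t\|\RR_1-\RR_0\|\leq K^2e^{-s/K}$. Consequently
$$\log\frac{\Theta(y,x_1)}{\Theta(y,x_0)}=\int_0^t\mathrm{tr}\,\delta U(s)\,ds$$
is bounded independently of $t$. This proves the second estimate, and Lemma \ref{l:ac}.\hfill$\square$

\end{document}
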